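\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{warning}{Warning}

\DeclareMathOperator{\dist}{\mathsf{d}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}

\title{Baum--Connes for two-dimensional CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Baum--Connes conjecture for groups acting properly cocompactly on two-dimensional CAT(0) complexes, or on finite products of them, and for all subgroups of such groups. The proof shows that these groups satisfy a subexponential form of rapid decay. For this we show, using curtains in a first step, that the norm of a positive operator of propagation $R$ can be seen, up to a subexponential factor, on a ball of radius linear in $R$.
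\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

The Baum--Connes conjecture predicts that, for a countable group $G$, the assembly map $K^{\mathrm{top}}_*(G)\to K_*(C^*_rG)$ is an isomorphism \cite{BCH}. Nonpositive curvature has long been known to give one half of this: the map is injective for all CAT(0) groups \cite{KS}. Surjectivity is much less well understood. It holds for groups acting properly on CAT(0) cube complexes, because hyperplanes give them the Haagerup property \cite{HK}. However, groups with property~(T) appear as soon as one allows polygons other than squares. In this paper we settle the conjecture for CAT(0) groups of dimension two.

By a \emph{CAT(0) 2--complex} we mean a CAT(0) polyhedral complex of dimension at most two, either piecewise Euclidean or piecewise hyperbolic, that has finitely many isometry types of cells. Nothing is assumed about the angles or the links.

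\begin{introthm} \label{ithm:BC}
Let $G$ be a group acting properly cocompactly by isometries on a finite product of CAT(0) 2--complexes. Every subgroup of $G$ satisfies the Baum--Connes conjecture.
\end{introthm}

\noindent In particular, if such a group is torsion-free, then its reduced $C^*$--algebra has no idempotents other than $0$ and $1$, as predicted by the Kadison--Kaplansky conjecture (see \cite{Val}).

To our knowledge, the most general earlier result for CAT(0) groups is the very recent \cite[Thm~1.4]{DR}, which proves the conjecture when the CAT(0) space has finite asymptotic Assouad--Nagata dimension. That hypothesis holds for buildings and for certain systolic complexes, but whether it holds for CAT(0) 2--complexes is an open question of Blufstein--Chepoi--Gui--Osajda \cite[Q.~5.1]{BCGO}. We do not answer their question. Instead, we establish a weaker property that turns out to be enough.

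\subsection{Decay}

Work of Lafforgue \cite{Laf} reduces the conjecture for a CAT(0) group to a comparison between two completions of its group algebra. The classical way to make the comparison is \emph{rapid decay} \cite{Jol}, which is known for groups acting on $\tilde A_2$ buildings \cite{RRS}, on CAT(0) complexes of equilateral triangles \cite{BP}, and on finite-dimensional CAT(0) cube complexes \cite{CR}. The idea of asking only that an exponential rate of decay should vanish comes from \cite{DR}. Below, $\lambda$ denotes the regular representation.

\begin{introdef}
A finitely generated group $G$ has \emph{subexponential decay} if for each $\delta>0$ there exists $C$ such that $\|\lambda(f)\|\le Ce^{\delta R}\|f\|_2$ whenever $f\in\C G$ is supported on the ball of radius $R$.
\end{introdef}

\begin{introthm} \label{ithm:decay}
Every group acting properly cocompactly by isometries on a finite product of CAT(0) 2--complexes has subexponential decay.
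\end{introthm}

\subsection{Localisation}

Theorem~\ref{ithm:decay} is deduced from a statement that does not involve a group. Let $T$ be a matrix with nonnegative entries, indexed by points of a metric space $X$, that has \emph{propagation} at most $R$: its entries vanish on pairs at distance greater than $R$. Write $N_T(r)$ for the supremum of the norms of its restrictions to balls of radius $r$. Comparisons between $N_T(r)$ and $\|T\|$ were introduced in \cite{CTWY} under the name of operator norm localisation. The following is our main technical result.

\begin{introthm} \label{ithm:localisation}
Let $X$ be a finite product of CAT(0) 2--complexes, and suppose that $X$ has bounded geometry. There is a constant $C$ such that, if $R\ge2$ and $T$ is a nonnegative matrix of propagation at most $R$, then
\[
\|T\| \,\le\, e^{C\sqrt R\log^2R}\,N_T(CR).
\]
\end{introthm}

\noindent What matters here is that the radius is linear in $R$ and the loss is subexponential. Together, these imply subexponential decay for a CAT(0) group of any dimension (Theorem~\ref{thm:decay}). That implication should be viewed as a variant of the result of \cite{DR} under a weaker hypothesis; see Remark~\ref{rem:AN}.

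\subsection{Walls without hyperplanes}

In a cube complex, estimates of this kind come from hyperplanes. Petyt--Spriano--Zalloum \cite{PSZ} showed that hyperplane arguments can be imitated in an arbitrary CAT(0) space by using \emph{curtains}, which are preimages of unit intervals under closest-point projections to geodesics. We use curtains in the first of our two steps.

In Section~\ref{sec:curtains}, we steer a path towards a point by asking on which side of the nearby curtains it should go. Curtains are thick, so the answers can be randomised in a way that changes gradually across each curtain. Because of this, nearby targets produce nearly the same random path, and we can localise $T$ to a ball of radius $O(R^2)$.

In Section~\ref{sec:dimension_two}, we pass from quadratic to linear. Here the walls are fibres of the closest-point projection to a ball, whose boundary is a graph in dimension two. We sort the entries $(x,y)$ of $T$ into subexponentially many classes so that, within a class, every wall between $x$ and $y$ is determined either by $x$ alone or by $y$ alone. A wall at the transition is then determined by both. This is in the spirit of the median and centroid arguments of \cite{CR,Sap}.

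\begin{warning}
The Baum--Connes conjecture is understood without coefficients throughout. We do not prove rapid decay, and the conjecture remains open for CAT(0) groups of higher dimension.
\end{warning}

\subsection{Further directions}

\noindent\textbf{Higher dimensions.}
Sections~\ref{sec:curtains}, \ref{sec:decay}, and~\ref{sec:assembly} apply to all CAT(0) groups. Thus the conjecture for all of them would follow from a version of Theorem~\ref{ithm:localisation} with loss $e^{o(R)}$. Our argument uses the fact that the branch points of a link are a definite distance apart, and we do not know what should replace this when links are not graphs.

\smallskip

\noindent\textbf{Polynomial bounds.}
Can the loss in Theorem~\ref{ithm:localisation} be made constant? Do all groups acting properly cocompactly on CAT(0) 2--complexes have rapid decay?

\subsection*{Summary of proof locations}

Theorem~\ref{ithm:localisation} combines Propositions~\ref{prop:quadratic} and~\ref{prop:linear}, and is proved at the end of Section~\ref{sec:dimension_two}. Theorem~\ref{ithm:decay} follows from it by Theorem~\ref{thm:decay}. Theorem~\ref{ithm:BC} then follows from Theorem~\ref{thm:assembly}.

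%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curtains and quadratic localisation} \label{sec:curtains}

Our reference for CAT(0) geometry is \cite{BH}. We shall repeatedly use that the metric is convex, and that closest-point projections to geodesics and to balls are 1--Lipschitz. Balls are closed. A metric space has \emph{bounded geometry} if for all $r,\eta>0$ there is some $n$ such that every ball of radius $r$ is a union of $n$ sets of diameter at most $\eta$. This holds for proper cocompact spaces, and it passes to subspaces.

\begin{definition}[Kernel]
Let $\Omega$ be a set with a map to $X$ such that every ball has finite preimage. We do not distinguish between elements of $\Omega$ and their images. A \emph{kernel} is a bounded operator $T$ on $\ell^2\Omega$ whose entries $T(x,y)$ are nonnegative. For $B\subset X$, let $T_B$ be the restriction of $T$ to the rows and columns lying in $B$, and set $N_T(r)=\sup_{z\in X}\|T_{B(z,r)}\|$.
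\end{definition}

Note that the norm of a kernel can be computed using nonnegative vectors, and so decreasing its entries cannot increase its norm. For the rest of this section, $X$ is any CAT(0) space of bounded geometry.

\subsection{Curtains as sensors}

\begin{definition}[Curtain \cite{PSZ}, coordinate]
Let $\alpha$ be a geodesic whose domain contains $[r-\frac12,r+\frac12]$ in its interior, and let $p:X\to\mathbf R$ record the parameter of the closest point of $\alpha$. The \emph{curtain} dual to $\alpha$ at $r$ is $h=p^{-1}[r-\frac12,r+\frac12]$. Its \emph{halfspaces} are $h^-=\{p<r-\frac12\}$ and $h^+=\{p>r+\frac12\}$. Its \emph{coordinate} $\varphi_h:X\to[0,1]$ is the truncation of $p-r+\frac12$ to $[0,1]$.
\end{definition}

The coordinate is 1--Lipschitz, and it equals $0$ on $h^-$ and $1$ on $h^+$.

\begin{lemma}[Curtains locate points] \label{lem:locate}
There exists $n_0$ such that for each $b\in X$ there is a set $H_b$ of at most $n_0$ curtains with the following property. Any two points of $B(b,7)$ at distance at least $6$ lie in opposite halfspaces of some element of $H_b$.
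\end{lemma}

\begin{proof}
Choose a 1--dense subset of $B(b,7)$ of uniformly bounded cardinality. For each pair $a,a'$ of its points with $\dist(a,a')\ge4$, take the curtain dual to $[a,a']$ at its midpoint. As the projection is 1--Lipschitz, $B(a,1)$ and $B(a',1)$ lie in opposite halfspaces of that curtain.
\end{proof}

Say that a choice of signs $\sigma\in\{\pm\}^{H_b}$ is \emph{compatible} with $q\in B(b,7)$ if there is no $h\in H_b$ for which $q\in h^{-\sigma(h)}$. For each $\sigma$ that is compatible with some point, fix such a point $b_\sigma$. By Lemma~\ref{lem:locate}, every point compatible with $\sigma$ is within $6$ of $b_\sigma$.

\begin{definition}[Curtain walk]
Fix a starting point in $X$ and a number $D\ge7$. The \emph{curtain walk} towards $x\in X$ proceeds as follows when it is at a point $b$.
\begin{itemize}
\item Let $\varphi_0$ be the truncation of $2-\dist(b,x)/D$ to $[0,1]$. Stop with probability $\sin^2(\frac\pi2\varphi_0)$.
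\item If the walk has not stopped, let $q\in[b,x]$ be the point at distance $7$ from $b$. Independently for each $h\in H_b$, set $\sigma(h)=+$ with probability $\sin^2(\frac\pi2\varphi_h(q))$, and set $\sigma(h)=-$ otherwise. Move to $b_\sigma$.
\end{itemize}
A \emph{history} $\omega$ is the sequence of outcomes up to the stop. It determines the final point $b(\omega)$. We write $P_x(\omega)$ for its probability.
\end{definition}

Any $\sigma$ that can occur is compatible with $q$, so each move decreases the distance to $x$ by at least $1$. The walk must stop once $\dist(b,x)\le D$, and it can only stop when $\dist(b,x)<2D$.

\subsection{Nearby targets}

The next lemma is an instance of the familiar principle that Hellinger distances between independent trials add in squares.

\begin{lemma} \label{lem:affinity}
There exists $C_0$ such that if $\dist(x,y)\le R\le D$, then
\[
\sum_\omega\sqrt{P_x(\omega)P_y(\omega)} \,\ge\, 1-\frac{C_0R^2}{D}.
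\]
\end{lemma}

\begin{proof}
Consider a single step from $b$, and write $d=\dist(b,x)$. Let $p_x$ and $p_y$ be the laws of its outcome for the two targets, and define the \emph{loss} at $b$ to be $1-\sum\sqrt{p_xp_y}$. Two coins with success probabilities $\sin^2s$ and $\sin^2s'$, where $s,s'\in[0,\frac\pi2]$, give $\sum\sqrt{p_xp_y}=\cos(s-s')\ge1-\frac12(s-s')^2$, and this sum is multiplicative over independent coins. Hence the loss is at most $\frac{\pi^2}8$ times the sum of the squares of the differences between the values of $\varphi_0$ and of the $\varphi_h(q)$. The latter terms only appear if both walks can continue, in which case $d>D$.

The two values of $\varphi_0$ differ by at most $R/D$, and they agree if $d\ge3D$. By convexity, the two points $q$ are at distance at most $14R/d$. The loss at $b$ is therefore at most $C_1R^2/\max\{d,D\}^2$, where $C_1$ depends only on $n_0$.

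Let $A(b)$ denote the sum in the statement for walks started at $b$. Conditioning on the first outcome shows that $1-A(b)$ is at most the loss at $b$ plus the largest value of $1-A(b_\sigma)$ among those $\sigma$ that can occur for both targets. By induction, $1-A(b)$ is at most the largest total loss along a possible walk towards $x$. Along such a walk, $d$ drops by at least $1$ at each step and exceeds $D$ at all steps except perhaps the last. The total is thus at most $C_1R^2(\frac1D+\frac2{D^2})$.
\end{proof}

\begin{proposition}[Quadratic localisation] \label{prop:quadratic}
There exists $C$ such that every kernel $T$ of propagation at most $R$, where $R\ge1$, has $\|T\|\le2N_T(CR^2)$.
\end{proposition}

\begin{proof}
We may assume that $C_0\ge4$. Let $D=2C_0R^2$. Given nonnegative vectors $\xi,\zeta\in\ell^2\Omega$, set $\xi_\omega(x)=\xi(x)\sqrt{P_x(\omega)}$, and similarly for $\zeta$. These vectors are supported in $B(b(\omega),2D)$, and $\sum_\omega\|\xi_\omega\|^2=\|\xi\|^2$. By Lemma~\ref{lem:affinity} and the Cauchy--Schwarz inequality,
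\[
\tfrac12\langle T\xi,\zeta\rangle \,\le\, \sum_\omega\langle T\xi_\omega,\zeta_\omega\rangle
\,\le\, N_T(2D)\sum_\omega\|\xi_\omega\|\|\zeta_\omega\| \,\le\, N_T(2D)\|\xi\|\|\zeta\|. \qedhere
\]
\end{proof}

\begin{remark}
CAT(0) groups were recently shown to have property~A \cite{LI}, and by \cite{Sak} this gives localisation at \emph{some} radius depending on $R$. We need a bound on that radius, because it enters the count of labels in Section~\ref{subsec:labels}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Linear localisation in dimension two} \label{sec:dimension_two}

In this section, $X$ is a CAT(0) 2--complex of bounded geometry. The link $\Lk(v)$ of any point $v\in X$ is a metric graph in which every loop of length less than $2\pi$ is null-homotopic \cite[Ch.~II.5]{BH}. As there are finitely many shapes, there is some $\theta>0$ such that all edges of all links have length at least $\theta$. (If $v$ is interior to a 2--cell, we regard its link as a single closed edge.) Fix $K$ large enough that
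\[
\eps=\frac\pi K<\min\Big\{\frac\theta3,\frac1{100}\Big\}.
\]
Also fix a basepoint $o$ and a number $R\ge2$. Write $u=\dist(o,\cdot)$ and $S_t=u^{-1}(t)$. For $0\le t\le u(a)$, let $a_t$ be the point of $[o,a]\cap S_t$. This is the projection of $a$ to $B(o,t)$.

\subsection{Fillings}

Let $\pi_v:X\smallsetminus\{v\}\to\Lk(v)$ be the continuous map sending $a$ to the initial direction of $[v,a]$.

\begin{lemma} \label{lem:short_projection}
If $v\notin[a,b]$, then the length of the path $\pi_v[a,b]$ is at most the comparison angle $\overline\angle_v(a,b)$, which is less than $\pi$.
\end{lemma}

\begin{proof}
By Alexandrov's lemma \cite[I.2.16]{BH}, if $c\in[a,b]$ then $\overline\angle_v(a,c)+\overline\angle_v(c,b)\le\overline\angle_v(a,b)$. Apply this to fine partitions of $[a,b]$, and use that angles are bounded by comparison angles.
\end{proof}

All chains have coefficients in $\Z/2$. When considering finitely many geodesic segments, we subdivide $X$ so that they lie in the 1--skeleton. Since $X$ is contractible and two-dimensional, every geodesic triangle then bounds a unique 2--chain, which we call its \emph{filling}.

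\begin{lemma}[Local form of fillings] \label{lem:local}
Let $\gamma$ be a geodesic triangle and let $v\notin\gamma$. Near $v$, the filling of $\gamma$ is the cone on the 1--cycle $\pi_v\gamma$ of $\Lk(v)$. In particular, its support lies in every subset of $X$ in which $\gamma$ is null-homotopic.
\end{lemma}

\begin{proof}
Near $v$, the filling is the cone on some 1--cycle $Z$. Removing a small cone neighbourhood of $v$ from it and applying $\pi_v$ shows that $\pi_v\gamma$ is homologous to $Z$. Homologous 1--cycles in a graph are equal. If $\gamma$ is null-homotopic in $X\smallsetminus\{v\}$, then $Z=0$.
\end{proof}

\begin{definition}[Sheet, thin pair]
Write $F(a,b)$ for the filling of the triangle with vertices $o,a,b$. The \emph{sheet} $Y(a,b)$ is the union of that triangle with the support of $F(a,b)$. For $t>0$, we say that $(a,b)$ is \emph{thin over $t$} if $\dist(a,b)\le2R$ and $u\ge t+KR$ on $[a,b]$.
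\end{definition}

Informally, a point $v\in S_t$ determines a wall, namely its preimage under the projection to $B(o,t)$, and $Y(a,b)\cap S_t$ is the chain of walls separating $a$ from $b$. Note that if $(a,b)$ is thin over $t$ and $v\in S_t$, then $\sin\frac12\overline\angle_v(a,b)\le\frac1K$, and hence $\overline\angle_v(a,b)\le\eps$.

\begin{lemma}[Slices] \label{lem:slice}
If $(a,b)$ is thin over $t$, then $Y(a,b)\cap S_t$ is contained in a path from $a_t$ of length at most $\dist(a,b)$. Moreover, it is not a union of disjoint closed sets $A\ni a_t$ and $B\ni b_t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, $Y=Y(a,b)$ lies in the union of the geodesics from $o$ to points of $[a,b]$. Hence $Y\cap S_t$ lies in the projection of $[a,b]$ to $B(o,t)$.

Suppose that $A$ and $B$ exist. By Tietze's theorem, there is a continuous map from $Y$ to the unit circle that sends $A$ to $1$, sends $B$ to $-1$, sends $Y\cap\{u\le t\}$ to the upper semicircle, and sends $Y\cap\{u\ge t\}$ to the lower one. The triangle meets $S_t$ only at $a_t$ and $b_t$, so it is mapped with degree $\pm1$. But it bounds a mod 2 chain in $Y$.
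\end{proof}

\begin{lemma}[Betweenness] \label{lem:between}
Let $(a,b)$ be thin over $t$, and let $v\in Y(a,b)\cap S_t$. For all $q\in X$ we have
\[
\dist(q,a_t)+\dist(q,b_t) \,\ge\, \dist(v,a_t)+\dist(v,b_t)-\eps\dist(q,v).
\]
In particular, $\dist(a_t,b_t)\ge\dist(v,a_t)+(1-\eps)\dist(v,b_t)$.
\end{lemma}

\begin{proof}
If $v\in\{a_t,b_t\}$, then this follows from the triangle inequality. Otherwise $v$ is not on the triangle, so the image of the triangle in $\Lk(v)$ is an essential loop, by Lemma~\ref{lem:local}.

We have $\dist(o,a_t)=\dist(o,v)$ and $\dist(a,a_t)\le\dist(a,v)$, so both $\overline\angle_v(o,a_t)$ and $\overline\angle_v(a_t,a)$ are at most $\frac\pi2$. The same holds for $b$. Suppose that $\pi_va_t$ and $\pi_vb_t$ were joined by a path of length less than $\pi-\eps$. This path would split the essential loop into two loops. By Lemma~\ref{lem:short_projection}, their lengths would be less than $\pi+(\pi-\eps)$ and $(\pi+\eps)+(\pi-\eps)$, so both would be null-homotopic. Thus $\angle_v(a_t,b_t)\ge\pi-\eps$.

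It follows that $\cos\angle_v(q,a_t)+\cos\angle_v(q,b_t)\le2\sin\frac\eps2\le\eps$ for every $q\ne v$. The CAT(0) law of cosines gives $\dist(q,a_t)\ge\dist(v,a_t)-\dist(q,v)\cos\angle_v(q,a_t)$, and similarly for $b_t$. Add these inequalities. For the last statement, take $q=b_t$.
\end{proof}

We now compare the sheet of a pair with those of two adjacent pairs.

\begin{definition}[Zigzag, exposed]
A \emph{zigzag} is a sequence $(x',y,x,y')$ of points in which consecutive terms are at distance at most $R$. It is \emph{over $t$} if $u\ge t+KR$ on $B(x,R)\cup B(y,R)$. Its \emph{exposed set} is the union of the closed 2--cells that appear in $F(x,y)$, but in neither $F(x,y')$ nor $F(x',y)$.
\end{definition}

If the zigzag is over $t$, then the pairs $(x,y)$, $(x,y')$, $(x',y)$, $(y,y')$, and $(x,x')$ are all thin over $t$. The next lemma is the heart of the argument, and it is the only place where $\theta$ is used.

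\begin{lemma}[Exposed sets descend] \label{lem:descend}
Let $E$ be the exposed set of a zigzag $(x',y,x,y')$ over $t$, and let $v\in E\cap S_t$.
\begin{enumerate}
\item The point $v$ lies in each of $Y(x,y)$, $Y(y,y')$, and $Y(x,x')$.
\item If $v\notin\{x'_t,y_t,x_t,y'_t\}$, then $E$ has points arbitrarily close to $v$ at which $u<t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain $F(x,y)+F(x,y')+F(y,y')$ is the filling of the triangle with vertices $x,y,y'$, so it is supported in $B(x,R)$, which misses $v$. Thus an exposed cell containing $v$ appears in $F(y,y')$. By symmetry it appears in $F(x,x')$, which proves~(1).

For~(2), let $n=\pi_vo$. If $a$ is one of the four points, then Lemma~\ref{lem:short_projection} shows that $\pi_v[o,a]$ is homotopic to a geodesic $g_a$ of $\Lk(v)$ that starts at $n$ and has length less than $\pi$. For each of the five thin pairs $(a,b)$, the path $\pi_v[a,b]$ is homotopic to a geodesic $g_{ab}$ of length at most $\eps$. By Lemma~\ref{lem:local}, near $v$ the chain $F(a,b)$ is the cone on
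\[
Z(a,b)=g_a+g_{ab}+g_b.
\]
A nonzero cycle has length at least $2\pi$, so we have the following.
\begin{itemize}
\item[$(*)$] If $Z(a,b)\ne0$, then both $g_a$ and $g_b$ have length more than $\pi-\eps$, and $Z(a,b)$ contains all but length $\eps$ of each of them.
\end{itemize}

Let $\beta$ be the set of edges of $\Lk(v)$ that lie in $Z(x,y)$, but in neither $Z(x,y')$ nor $Z(x',y)$. Since cycles are unions of edges, $E$ is the cone on $\beta$ near $v$. In particular $\beta$ is nonempty, so it has length at least $\theta$. If $Z(x,y')$ and $Z(x',y)$ were both nonzero, then $(*)$ would show that $\beta$ meets each of $g_x$, $g_y$, and $g_{xy}$ in length at most $\eps$. This is impossible because $3\eps<\theta$.

By symmetry, we may therefore assume that $Z(x,y')=0$. As $Z(x,x')=Z(x,y)+Z(x',y)$, the set $\beta$ consists of the edges common to $Z(x,y)$ and $Z(x,x')$. Both cycles are nonzero, so by $(*)$ the set $\beta$ contains all but length $2\eps$ of $g_x$. Hence it contains a direction at distance less than $\frac\pi2$ from $n$. By the first variation formula \cite[II.3.6]{BH}, the function $u$ decreases in that direction.
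\end{proof}

\subsection{Labels} \label{subsec:labels}

By Lemma~\ref{lem:descend}, an exposed set can be followed towards $o$ until it meets one of four geodesics. Our next aim is to prevent this from happening by recording a small amount of information about each pair.

Let $\rho\ge R$, and let $\eta=\frac1{100}$. An \emph{arrow} is an ordered pair $e=(x,y)$ of points of $B(o,\rho)$ with $\dist(x,y)\le R$. Fix an integer $k>K+2$, and consider only those arrows with $kR\le u(x)<(k+1)R$. Set
\[
s=(k-K-2)R.
\]
Any zigzag $(x',y,x,y')$ for which $(x,y)$ is such an arrow is over every $t\in(0,s]$.

The \emph{width} of $e$ is the function $w_e(t)=\dist(x_t,y_t)$ on $[0,s]$. It is convex, nondecreasing, and 2--Lipschitz, with $w_e(0)=0$ and $w_e\le R$. We call $e$ \emph{wide} if $w_e(s)\ge1$.

\begin{lemma}[Breakpoints] \label{lem:breakpoints}
For each wide arrow $e$ there are numbers $0<\tau_0<\dots<\tau_J=s$ in $s+\eta\Z$, where $J=O(\sqrt R\log\rho)$, with the following properties. We have $1\le w_e(\tau_0)\le1+2\eta$, and the piecewise linear function $\overline w_e$ interpolating $w_e$ at the $\tau_i$ satisfies $\overline w_e-2\eta\le w_e\le\overline w_e$ on $[\tau_0,s]$.
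\end{lemma}

\begin{proof}
Let $\tau_0$ be the least nonnegative element of the grid $s+\eta\Z$ at which $w_e\ge1$. On $[\tau_0,s]$, convexity shows that the one-sided derivatives of $w_e$ lie in $[\frac1\rho,2]$. Mark the points at which $w_e$ is a multiple of $\sqrt R$, and the points at which its derivative first reaches each integer power of $e^{\eta/\sqrt R}$. There are $O(\sqrt R\log\rho)$ marks. The breakpoints are $\tau_0$, $s$, and the ends of all grid intervals in $[\tau_0,s]$ that contain a mark.

If consecutive breakpoints differ by $\eta$, then $w_e$ varies by at most $2\eta$ between them. Otherwise there is no mark between them, so $w_e$ grows by at most $\sqrt R$ and its derivative grows by a factor of at most $e^{\eta/\sqrt R}$. In that case $\overline w_e-w_e\le(e^{\eta/\sqrt R}-1)\sqrt R\le2\eta$.
\end{proof}

By bounded geometry, we can fix, for each $z\in X$, a numbered partition of $B(z,1)$ into a uniformly bounded number of parts of diameter at most $\eta$.

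\begin{definition}[Label]
The \emph{label} of a wide arrow $e=(x,y)$ consists of $k$, the breakpoints $\tau_i$, and the following data for each $i$.
\begin{itemize}
\item The integer $\lfloor w_e(\tau_i)/\eta\rfloor$.
\item The number of the part of $B(x_{\tau_i},1)$ containing the point of $[x_{\tau_i},y_{\tau_i}]$ at distance $1$ from $x_{\tau_i}$.
\item The corresponding number with the roles of $x$ and $y$ exchanged.
\end{itemize}
The label of an arrow that is not wide is just $k$.
\end{definition}

Each breakpoint contributes $O(\log\rho)$ bits, so there are $\exp O(\sqrt R\log^2\rho)$ labels in total. If wide arrows $e$ and $e'$ have the same label, then $|w_e-w_{e'}|\le3\eta$ on $[\tau_0,s]$.

\begin{lemma}[Margins] \label{lem:margin}
Let $e=(x,y)$ and $e'=(x,y')$ be wide arrows with the same label, and let $t\in[\tau_0,s]$. Every $v\in Y(y,y')\cap S_t$ has $\dist(v,x_t)\ge0.9$. The same holds with the roles of first and second coordinates exchanged.
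\end{lemma}

\begin{proof}
Let $q_i\in[x_{\tau_i},y_{\tau_i}]$ be the point at distance $1$ from $x_{\tau_i}$. It is within $\eta$ of the corresponding point for $e'$. If $t=\tau_i$, let $q=q_i$. If $\tau_i<t<\tau_{i+1}$, let $q$ divide $[q_i,q_{i+1}]$ in the ratio in which $t$ divides $[\tau_i,\tau_{i+1}]$. Convexity of the metric gives
\[
\dist(q,x_t)\le1, \qquad \dist(q,y_t)\le\overline w_e(t)-1, \qquad \dist(q,y'_t)\le\overline w_{e'}(t)-1+\eta.
\]
Write $W=w_e(t)+w_{e'}(t)$ and $m=\dist(v,x_t)$. We have $\dist(q,y_t)+\dist(q,y'_t)\le W-2+5\eta$, whereas $\dist(v,y_t)+\dist(v,y'_t)\ge W-2m$ by the triangle inequality. As $\dist(q,v)\le m+1$, Lemma~\ref{lem:between} yields
\[
W-2+5\eta \,\ge\, W-2m-\eps(m+1).
\]
Hence $m\ge(2-5\eta-\eps)/(2+\eps)\ge0.9$. The other case is identical.
\end{proof}

\begin{lemma}[Nothing is exposed] \label{lem:covered}
If the wide arrows $(x,y)$, $(x,y')$, and $(x',y)$ have the same label, then
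\[
Y(x,y)\cap S_s \,\subset\, Y(x,y')\cup Y(x',y).
\]
\end{lemma}

\begin{proof}
The point $x_s$ lies in $Y(x,y')$, and $y_s$ lies in $Y(x',y)$. Every other point of $Y(x,y)\cap S_s$ lies in a cell of $F(x,y)$. It therefore suffices to show that the exposed set $E$ of the zigzag $(x',y,x,y')$ misses $u^{-1}[\tau_0,s]$.

If not, then by compactness there is a point $v\in E\cap u^{-1}[\tau_0,s]$ that minimises $t=u(v)$. By Lemmas~\ref{lem:descend}(1) and~\ref{lem:margin}, both $\dist(v,x_t)$ and $\dist(v,y_t)$ are at least $0.9$. Writing $e=(x,y)$, Lemma~\ref{lem:between} now shows that
\[
w_e(t) \,\ge\, \max\{\dist(v,x_t),\dist(v,y_t)\}+0.8.
\]
In particular $w_e(t)\ge1.7$, so $t>\tau_0$. If $v=y'_t$, then $\dist(v,x_t)$ is the width of $(x,y')$ at $t$, which is at least $w_e(t)-3\eta$. This contradicts the displayed inequality, so $v\ne y'_t$. Similarly $v\ne x'_t$. We know that $v\ne x_t,y_t$, so Lemma~\ref{lem:descend}(2) applies, and it contradicts the minimality of $t$.
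\end{proof}

\begin{corollary}[Meeting points] \label{cor:meeting}
Let $\mathcal E$ be a set of wide arrows with a common label. For each first coordinate $x$ and each second coordinate $y$ that occur in $\mathcal E$, set
\[
A(x)=S_s\cap\bigcap_{(x,y')\in\mathcal E}Y(x,y'), \qquad\quad A'(y)=S_s\cap\bigcap_{(x',y)\in\mathcal E}Y(x',y).
\]
If $(x,y)\in\mathcal E$, then $A(x)\cap A'(y)\ne\varnothing$.
\end{corollary}

\begin{proof}
Both sets are closed subsets of $Y(x,y)\cap S_s$, with $x_s\in A(x)$ and $y_s\in A'(y)$. By Lemma~\ref{lem:covered}, a point of $Y(x,y)\cap S_s$ that is missed by some $Y(x,y')$ lies in every $Y(x',y)$. Thus the two sets cover $Y(x,y)\cap S_s$, and by Lemma~\ref{lem:slice} they cannot be disjoint.
\end{proof}

\subsection{Decomposing a kernel}

\begin{proposition}[Linear localisation] \label{prop:linear}
There exists $C$, depending only on $X$, with the following property. If $\rho\ge R\ge2$ and $T$ is a kernel of propagation at most $R$ on a finite set $\Omega$ that maps into a ball of radius $\rho$, then
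\[
\|T\| \,\le\, e^{C\sqrt R\log^2\rho}\,N_T\big((K+6)R\big).
\]
\end{proposition}

\begin{proof}
Let $o$ be the centre of the ball, so that every nonzero entry of $T$ corresponds to an arrow. We shall write $T$ as a sum of $\exp O(\sqrt R\log^2\rho)$ kernels, each of norm at most $N=N_T((K+6)R)$.

The entries $(x,y)$ with $u(x)<(K+3)R$ form one summand. It is supported in $B(o,(K+4)R)$, so it has norm at most $N$. Sort the remaining entries by their labels, and let $\mathcal E$ be one of the resulting classes. If its arrows are wide, define $A(x)$ and $A'(y)$ as in Corollary~\ref{cor:meeting}. If not, set $A(x)=B(x_s,1)$ and $A'(y)=\{y_s\}$. In either case, $A(x)$ meets $A'(y)$ for every $(x,y)\in\mathcal E$.

By bounded geometry, $X$ has a partition into \emph{tiles} of diameter at most $1$ such that every unit ball meets a uniformly bounded number of tiles. By Lemma~\ref{lem:slice}, each $A(x)$ and each $A'(y)$ meets $O(R)$ tiles. Enumerate these as $Q_1(x),Q_2(x),\dots$ and $Q'_1(y),Q'_2(y),\dots$, respectively. Each $(x,y)\in\mathcal E$ has $Q_i(x)=Q'_j(y)$ for some $i$ and $j$. Choosing such a pair for each entry divides $\mathcal E$ into $O(R^2)$ subclasses.

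Let $T'$ be the part of $T$ given by the subclass with indices $(i,j)$. It is block diagonal, with one block for each tile $Q$. The rows of that block have $Q_i(x)=Q$, and its columns have $Q'_j(y)=Q$. If $(x,y)$ is a nonzero entry of the block, then $\dist(x,x_s)\le(K+3)R$ and $Q$ meets $B(x_s,R)$. Hence $x$ and $y$ are within $(K+6)R$ of every point of $Q$. Every block therefore has norm at most $N$, and so does $T'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:localisation}]
Let $X=X_1\times\dots\times X_n$. By Proposition~\ref{prop:quadratic}, there is a ball $B$ of radius $\rho=O(R^2)$ with $\|T\|\le3\|T_B\|$. The kernel $T_B$ is indexed by a finite set. Map that set to $X_1$, which has bounded geometry, and apply Proposition~\ref{prop:linear}. At the cost of a factor $\exp O(\sqrt R\log^2R)$, this restricts us to a subset whose projection to $X_1$ lies in a ball of radius $O(R)$. After doing the same in the other factors in turn, we are left with a subset of a ball of radius $O(R)$ in $X$.
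\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From localisation to decay} \label{sec:decay}

Now let $G$ be a group acting properly cocompactly by isometries on an arbitrary proper CAT(0) space $X$. Fix $o\in X$, and let $c_0$ be such that $Go$ is $c_0$--dense. The function $|g|=\dist(o,go)$ is comparable to word length, so it can be used to test for subexponential decay. There is a constant $\nu$ such that
\[
V(r)=\sup_{a,b\in X}\big|\{g\in G\,:\,\dist(ga,b)\le r\}\big| \,\le\, e^{\nu(r+1)}.
\]
We consider kernels on $\Omega=G$, mapped to $X$ by $g\mapsto go$.

\begin{theorem} \label{thm:decay}
Suppose that there exist $K_1\ge1$ and a function $\gamma(R)=o(R)$ such that $\|T\|\le e^{\gamma(R)}N_T(K_1R)$ for every kernel $T$ of propagation at most $R$. Then $G$ has subexponential decay.
\end{theorem}

\begin{remark} \label{rem:AN}
The hypothesis holds with constant $\gamma$ if $X$ has finite asymptotic Assouad--Nagata dimension. Indeed, $X$ is then covered by boundedly many families, each consisting of $3R$--separated sets of diameter $O(R)$, and sorting the rows of $T$ by family writes it as a bounded sum of block diagonal kernels. This is the setting of \cite{DR}.
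\end{remark}

The idea is to count closed walks. A walk that nearly fills a ball knows where the centre of that ball is, and so few of its translates can lie in the same ball.

Let $f\in\C G$ be nonzero, nonnegative, symmetric under inversion, and supported on $\{|g|\le R\}$. The kernel $T(g,h)=f(g^{-1}h)$ is self-adjoint and $G$--invariant, and it has propagation at most $R$ and norm $\|\lambda(f)\|$. Write $N=N_T$.

\begin{lemma}[Counting closed walks] \label{lem:walks}
If $p\ge2$ is even and $c_0\le r'\le r$, then
\[
N(r)^p \,\le\, V(r)^2N(r')^p \,+\, V\Big(\sqrt{r^2-(r'-c_0)^2}\Big)\|T\|^{p-2}\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
A \emph{closed walk} is a sequence $(g_0,\dots,g_p)$ in $G$ with $g_p=g_0$. Its weight is $\prod_iT(g_i,g_{i+1})$, and its centre and radius are the circumcentre and circumradius of $\{g_io\}$. Call it \emph{based} if $g_0=1$, and \emph{small} if its radius is at most $r'-c_0$. The total weight of all based walks is
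\[
\langle T^p\delta_1,\delta_1\rangle \,\le\, \|T\|^{p-2}\|T\delta_1\|^2 \,=\, \|T\|^{p-2}\|f\|_2^2.
\]
A small based walk lies in $B(go,r')$ for some $g$ with $|g|\le r'$. The based walks in one such ball have total weight at most $N(r')^p$. Hence the small based walks have total weight at most $V(r)N(r')^p$.

Let $B=B(z,r)$. We have $\|T_B\|^p\le\tr(T_B^p)$, and the trace is the total weight of the closed walks in $B$. Each of these is a translate of a unique based walk, and every based walk has at most $V(r)$ translates in $B$.

Suppose that a walk in $B$ has centre $c$ and radius $m$. The function $\Phi=\max_i\dist(\cdot,g_io)^2$ is minimised at $c$. By the CAT(0) inequality, the point a fraction $t$ of the way along $[c,z]$ has $\Phi\le(1-t)m^2+tr^2-t(1-t)\dist(c,z)^2$. Letting $t\to0$ gives $\dist(c,z)^2\le r^2-m^2$. Thus a based walk that is not small has at most $V(\sqrt{r^2-(r'-c_0)^2})$ translates in $B$. Sum over based walks and take the supremum over $z$.
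\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Replacing a general $f$ by $g\mapsto|f(g)|+|f(g^{-1})|$, it suffices to treat $f$ as above, and to consider only large $R$. Fix $\delta\in(0,1)$ and let $n=\lceil K_1^2/\delta^2\rceil$. For $1\le j\le n$, set $r_j=\delta R\sqrt j$, so that $K_1R\le r_n\le(K_1+1)R$. Choose $\Lambda>1$, independently of $R$, such that $V(r_n)^2e^{-\Lambda\delta R}\le\frac12e^{-3\delta R}$ for all $R\ge1$. Let $\theta_j=\delta\Lambda^{1-j}$.

By hypothesis, $N(r_n)\ge e^{-\theta_nR}\|T\|$ once $R$ is large. Let $j$ be minimal such that $N(r_j)\ge e^{-\theta_jR}\|T\|$. If $j=1$, then bounding $N(r_1)$ by a Hilbert--Schmidt norm gives
\[
\|T\|^2 \,\le\, e^{2\delta R}\,V(\delta R)\,\|f\|_2^2.
\]

If $j>1$, choose an even $p\ge2$ with $\delta\le p\theta_j\le3\delta$. As $\theta_{j-1}=\Lambda\theta_j$, we have
\[
N(r_j)^p\ge e^{-3\delta R}\|T\|^p \qquad\text{and}\qquad N(r_{j-1})^p\le e^{-\Lambda\delta R}\|T\|^p.
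\]
For large $R$ we also have $r_{j-1}\ge c_0$ and $r_j^2-(r_{j-1}-c_0)^2\le\delta^2R^2+2c_0r_n\le(2\delta R)^2$. Apply Lemma~\ref{lem:walks} with $r=r_j$ and $r'=r_{j-1}$. By the choice of $\Lambda$, the first term on its right-hand side is at most half of its left-hand side, and we deduce that
\[
\|T\|^2 \,\le\, 2e^{3\delta R}\,V(2\delta R)\,\|f\|_2^2.
\]
In both cases, $\|T\|^2\le2e^{\nu}e^{(3+2\nu)\delta R}\|f\|_2^2$. As $\delta$ was arbitrary, this completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The assembly map} \label{sec:assembly}

It remains to pass from decay to $K$--theory. This step follows the pattern set by Lafforgue, with subexponential decay in place of rapid decay as in \cite{DR}. Recall that an \emph{unconditional completion} of $\C H$ is a completion in a submultiplicative norm for which $\|f\|\le\|f'\|$ whenever $|f|\le|f'|$ pointwise. We use two known results.

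\begin{theorem}[{\cite{Laf}}] \label{thm:lafforgue}
Let $H$ be a countable group acting properly by isometries on a uniformly locally finite, weakly geodesic, strongly bolic metric space. For every unconditional completion $\mathcal A$ of $\C H$, the assembly map $K_*^{\mathrm{top}}(H)\to K_*(\mathcal A)$ is an isomorphism. If the norm of $\mathcal A$ dominates that of $C^*_rH$, then composing with $K_*(\mathcal A)\to K_*(C^*_rH)$ gives the Baum--Connes assembly map.
\end{theorem}

CAT(0) spaces are geodesic and strongly bolic (see \cite{KS,BK}). Hence an orbit of a proper cocompact action, with the induced metric, satisfies the hypotheses on the space. Theorem~\ref{thm:lafforgue} is applied in this way in \cite{CR}.

\begin{theorem}[{\cite{Nic}; see also \cite[Lem.~1.7.2]{Laf}}] \label{thm:nica}
Let $\phi:\mathcal A\to\mathcal B$ be a continuous unital morphism of Banach algebras with dense image, and let $\mathcal D\subset\mathcal A$ be a dense subalgebra. If $a$ and $\phi(a)$ have the same spectrum for every $k$ and every $a\in M_k(\mathcal D)$, then $\phi$ induces an isomorphism in $K$--theory.
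\end{theorem}

\begin{theorem} \label{thm:assembly}
Let $G$ be a group acting properly cocompactly by isometries on a proper CAT(0) space. If $G$ has subexponential decay, then every subgroup $H\le G$ satisfies the Baum--Connes conjecture.
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the completion of $\C H$ in the norm $\|f\|_{\mathcal A}=\|\lambda(|f|)\|$. This is an unconditional completion, and its norm dominates that of $C^*_rH$. Since $H$ acts properly on an orbit of $G$, Theorem~\ref{thm:lafforgue} reduces us to showing that $\mathcal A\to C^*_rH$ is an isomorphism in $K$--theory.

The regular representation of $G$ restricts to a multiple of that of $H$. Thus, for each $\delta>0$ there exists $C$ such that every $f\in\C H$ supported on $\{|g|\le R\}$ has
\[
\|f\|_{\mathcal A} \,\le\, Ce^{\delta R}\|f\|_2 \,\le\, Ce^{\delta R}\|\lambda(f)\|.
\]
If the entries of $a\in M_k(\C H)$ are supported on $\{|g|\le R\}$, then those of $a^n$ are supported on $\{|g|\le nR\}$. Apply the inequality to the entries of $a^n$, take $n$th roots, and let $n\to\infty$ and then $\delta\to0$. This shows that $a$ has the same spectral radius in $M_k(\mathcal A)$ as in $M_k(C^*_rH)$.

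Now suppose that $a\in M_k(\C H)$ is invertible in $M_k(C^*_rH)$. Approximating its inverse gives $b\in M_k(\C H)$ such that $1-ab$ and $1-ba$ have norm less than $1$ in $M_k(C^*_rH)$. They therefore have spectral radius less than $1$ in $M_k(\mathcal A)$, so $ab$ and $ba$ are invertible there, and hence so is $a$. Applying this to the elements $a-z$, for $z\in\C$, shows that the two spectra agree. Theorem~\ref{thm:nica} completes the proof.
\end{proof}

\begin{thebibliography}{CTWY08}

\bibitem[BCGO26]{BCGO} M.~Blufstein, V.~Chepoi, H.~Gui, and D.~Osajda. Assouad--Nagata dimension of systolic complexes with almost flat intervals. arXiv:2611.05763, 2026.

\bibitem[BCH94]{BCH} P.~Baum, A.~Connes, and N.~Higson. Classifying space for proper actions and $K$-theory of group $C^*$-algebras. \emph{Contemp. Math.}, 167, 1994.

\bibitem[BH99]{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

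\bibitem[BK02]{BK} M.~Bucher and A.~Karlsson. On the definition of bolic spaces. \emph{Expo. Math.}, 20, 2002.

\bibitem[BP07]{BP} S.~Barr\'e and M.~Pichot. Intermediate rank and property RD. Preprint, 2007.

\bibitem[CR05]{CR} I.~Chatterji and K.~Ruane. Some geometric groups with rapid decay. \emph{Geom. Funct. Anal.}, 15, 2005.

\bibitem[CTWY08]{CTWY} X.~Chen, R.~Tessera, X.~Wang, and G.~Yu. Metric sparsification and operator norm localization. \emph{Adv. Math.}, 218, 2008.

\bibitem[DR26]{DR} \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}. arXiv:2612.24252, 2026.

\bibitem[HK01]{HK} N.~Higson and G.~Kasparov. $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space. \emph{Invent. Math.}, 144, 2001.

\bibitem[Jol90]{Jol} P.~Jolissaint. Rapidly decreasing functions in reduced $C^*$-algebras of groups. \emph{Trans. Amer. Math. Soc.}, 317, 1990.

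\bibitem[KS03]{KS} G.~Kasparov and G.~Skandalis. Groups acting properly on ``bolic'' spaces and the Novikov conjecture. \emph{Ann. of Math.}, 158, 2003.

\bibitem[Laf02]{Laf} V.~Lafforgue. $K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes. \emph{Invent. Math.}, 149, 2002.

\bibitem[LI26]{LI} \emph{Linear isoperimetric inequalities in cocompact Hadamard spaces}. arXiv:2612.22848, 2026.

\bibitem[Nic08]{Nic} B.~Nica. Relatively spectral morphisms and applications to $K$-theory. \emph{J. Funct. Anal.}, 255, 2008.

\bibitem[PSZ22]{PSZ} H.~Petyt, D.~Spriano, and A.~Zalloum. Hyperbolic models for CAT(0) spaces. arXiv:2207.14127, 2022.

\bibitem[RRS98]{RRS} J.~Ramagge, G.~Robertson, and T.~Steger. A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings. \emph{Geom. Funct. Anal.}, 8, 1998.

\bibitem[Sak14]{Sak} H.~Sako. Property A and the operator norm localization property for discrete metric spaces. \emph{J. Reine Angew. Math.}, 690, 2014.

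\bibitem[Sap15]{Sap} M.~Sapir. The rapid decay property and centroids in groups. \emph{J. Topol. Anal.}, 7, 2015.

\bibitem[Val02]{Val} A.~Valette. \emph{Introduction to the Baum--Connes conjecture}. Birkh\"auser, 2002.

\end{thebibliography}

\end{document}
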